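\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\setenumerate{leftmargin=*}

\numberwithin{equation}{section}
\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{coro}[subsection]{Corollary}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\norm}[1]{\|#1\|}

\title[The Oppenheim conjecture with missing digits]{The Oppenheim conjecture for integers with missing digits, with a polynomial rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

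\begin{document}

\begin{abstract}
We show that the Oppenheim conjecture remains true, with a polynomial rate, when the variables are required to omit prescribed digits in a large base. The proof rests on a power saving estimate, uniform in the frequency, for exponential sums over solutions of the Oppenheim inequality in three variables. This estimate combines effective equidistribution with decoupling for the cone.
\end{abstract}

\maketitle

\section{Introduction}

Fix an integer $b\geq2$ and a set of digits $\cD\subset\{0,\dots,b-1\}$. Let $\cC$ be the set of nonzero integers whose absolute value, written in base $b$, has no digit in $\cD$. Our main result is the following.

\begin{thm}\label{thm:digits}
Suppose that $b\geq b_0$ and $\#\cD\leq b^{\kappa_1}$. Let $Q$ be a nondegenerate indefinite ternary quadratic form, and let $T$ be sufficiently large in terms of $Q$ and $b$. Then one or both of the following statements is true.
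\begin{enumerate}
\item For each real $s$ with $|s|\leq T^{\kappa_1}$, there are at least $T^{0.99}$ vectors $v\in\cC^3$ with $\norm v\leq T$ and
\[
|Q(v)-s|\leq T^{-\kappa_1}.
\]
\item There are $\lambda\in\R$ and an integral form $Q'$ with $\norm{Q'}\leq T^{1/10}$ and
\[
\norm{Q-\lambda Q'}\leq T^{-1/3}.
\]
\end{enumerate}
Here $b_0$ and $\kappa_1>0$ are absolute constants.
\end{thm}

Call a form \emph{irrational} if it is not a multiple of an integral form. For an irrational form, part~(2) fails for arbitrarily large $T$. If the coefficients are also algebraic, it fails for all large $T$, by Roth's theorem. The first of these facts leads to a statement with no Diophantine hypothesis.

\begin{coro}\label{cor:digits}
For each $n\geq3$ there are $b_0(n)$ and $\gamma(n)>0$ with the following property. Suppose that $b\geq b_0(n)$ and $\#\cD\leq b^{\gamma(n)}$. Let $Q$ be a nondegenerate, indefinite, irrational quadratic form in $n$ variables, and let $s\in\R$. Then infinitely many $v\in\cC^n$ satisfy
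\[
0<|Q(v)-s|<\norm v^{-\kappa_1/2}.
\]
In particular, $Q(\cC^n)$ is dense in $\R$.
\end{coro}

This also has content in a small base $b_1$, such as $2$ or $10$: the coordinates of $v$ can be made to avoid any given string of $2m$ digits, once $m$ is large in terms of $n$. Indeed, take $b=b_1^m$ and let $\cD$ consist of the at most $m+1$ substrings of length $m$.

The density of $Q(\Z^n)$ is due to Margulis~\cite{Mar}. Lindenstrauss and Margulis~\cite{LM} gave a logarithmic rate for ternary forms. Lindenstrauss, Mohammadi, Wang and Yang~\cite{LMWY1,LMWY2} gave a polynomial rate, through an equidistribution theorem that we use as a black box; see~\cite{Lin,LMY} for later theorems of that kind. If $\cD$ is nonempty, the density of $\cC$ in $[-T,T]$ decays like a power of $T$, and membership in $\cC$ is a condition at every scale between $1$ and $T$. The results just quoted therefore do not by themselves produce solutions in $\cC^3$. Primes with missing digits were found by Maynard~\cite{May}, and Waring's problem for such integers was treated by Biggs~\cite{Big} and Green~\cite{Gre}. We do not know of an earlier result on the values of irrational ternary forms at such integers.

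As in~\cite{DM,May} and in Yu's work~\cite{Yu} on points near manifolds, we use the fact that the Fourier transform of $\cC$ has small $L^1$ norm. What has to be supplied is an estimate for the Fourier transform of the set of solutions which is valid at every frequency. We now state this estimate.

Put
\[
Q_0(x)=x_2^2-2x_1x_3\qquad\text{and}\qquad p(r)=(r^2/2,\,-r,\,1),
\]
so that $Q_0(p(r))=0$. Every nondegenerate indefinite ternary form can be written as $Q=c\,Q_0\circ g$ with $c\neq0$ and $g\in\SL_3(\R)$, and we fix such an expression. Fix also a smooth function $\phi\geq0$ with integral $1$ and compact support in $(0,1/2)$, and put $f(h)=\phi(h-1)$. Let $\sigma$ be the image of the measure $f(h)\dd h\dd r$ on $[1,2]\times[0,1]$ under
\[
(h,r)\longmapsto h\,g^{-1}p(r).
\]
This is a probability measure on the cone $Q=0$. Write $e(t)=e^{2\pi it}$.

\begin{thm}\label{thm:fourier}
Let $R$ be sufficiently large in terms of $Q$, and let $T\geq R^{A_1}$. Then one or both of the following statements is true.
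\begin{enumerate}
\item For each real $s$ with $|s|\leq R^{\kappa_2}$ there is a function $\nu:\Z^3\to[0,R/T]$, supported on vectors with $0<\norm v\ll_Q T$ and $|Q(v)-s|\leq R^{-\kappa_2}$, such that
\[
\biggl|\sum_{v\in\Z^3}\nu(v)e(\xi\cdot v)-\int e(T\xi\cdot x)\dd\sigma(x)\biggr|\leq R^{-\kappa_2}
\]
for all $\xi\in[-\frac12,\frac12]^3$.
\item There are $\lambda\in\R$ and an integral form $Q'$ with $\norm{Q'}\leq R$ and
\[
\norm{Q-\lambda Q'}\leq T^{-1/2}.
\]
\end{enumerate}
Here $A_1\geq1000$ and $\kappa_2\in(0,1)$ are absolute constants.
\end{thm}

The integral in part~(1) equals $1$ at $\xi=0$, and is $\ll(T\norm\xi)^{-1/2}$ elsewhere. The function $\nu$ is a natural weight on the solutions, modified so as to discard a small set of directions.

In dynamical terms, Theorem~\ref{thm:fourier} bounds the fiberwise Fourier coefficients of a unipotent orbit in a torus bundle over $\SL_3(\R)/\SL_3(\Z)$. For horospherical orbits, estimates of this type are due to Str\"ombergsson~\cite{Str} and Kim~\cite{Kim}. The orbit here is not horospherical. The theorem of~\cite{LMWY1,LMWY2} lets us treat a short piece of it as if it came from a random lattice, but gives no control of the character induced on that lattice. We thus need cancellation for a random lattice against all of its characters at once. This is Proposition~\ref{prop:random}, the main new step.

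Theorem~\ref{thm:fourier} also applies to difference sets with no structure at all.

\begin{thm}\label{thm:dense}
Let $Q$ be a nondegenerate indefinite ternary quadratic form, and let $T$ be sufficiently large in terms of $Q$. Then one or both of the following statements is true.
\begin{enumerate}
\item If $S\subset\Z^3\cap[1,T]^3$ has at least $T^{3-\kappa_1}$ elements and $|s|\leq T^{\kappa_1}$, then there are distinct $v,v'\in S$ with
\[
|Q(v-v')-s|\leq T^{-\kappa_1}.
\]
\item Part~(2) of Theorem~\ref{thm:digits} holds.
\end{enumerate}
\end{thm}

Our constants depend on the exponent in~\cite{LMWY1,LMWY2}, and we have not computed them. In particular, the case of a single missing decimal digit is not reached.

\section{The steps of the proof}

We first prove the estimate for a random lattice, then transfer it to a fixed form, and finally deduce the arithmetic statements.

Vectors carry the supremum norm. We write $\widehat F(y)=\int F(x)e(y\cdot x)\dd x$, and similarly for measures and for functions on $\Z^3$. Let $X$ be the space of unimodular lattices in $\R^3$, with Haar probability measure $m_X$. The characters of $\Lambda\in X$ are the maps $x\mapsto e(\xi\cdot x)$ with $\xi\in\R^3/\Lambda^*$, where $\Lambda^*$ is the dual lattice. The group $\SL_3(\R)$ acts on pairs by $g(\Lambda,\chi)=(g\Lambda,\chi\circ g^{-1})$.

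\subsection*{The theorems of~\cite{LMWY1,LMWY2} and~\cite{BD}}
The group $H=\SO(Q_0)^\circ$ contains
\[
a(T)=\begin{pmatrix}T&0&0\\0&1&0\\0&0&T^{-1}\end{pmatrix}
\quad\text{and}\quad
u_r=\begin{pmatrix}1&r&r^2/2\\0&1&r\\0&0&1\end{pmatrix}.
\]
On the half space $x_3>0$ we use the coordinates $h=x_3$, $\theta=-x_2/x_3$ and $s=Q_0(x)$. Then
\begin{equation}\label{eq:coord}
x=h\,p(\theta)-\tfrac{s}{2h}(1,0,0),\qquad \mathrm dx=\tfrac12\dd h\dd\theta\dd s,
\end{equation}
and $a(T)u_r$ sends $(h,\theta,s)$ to $(h/T,\,T(\theta-r),\,s)$.

\begin{thm}[{\cite[Thm.~1.3]{LMWY1}}, proved in~\cite{LMWY2}]\label{thm:LMWY}
There are absolute $A_0,\kappa_0>0$ and a Sobolev norm $\mathcal S$ with the following property. Let $\Lambda\in X$, let $R_0$ be large in terms of $\Lambda$, and let $N\geq R_0^{A_0}$. Then either
\begin{equation}\label{eq:equi}
\biggl|\int_0^1\varphi(a(N)u_r\Lambda)\dd r-\int\varphi\dd m_X\biggr|\leq\mathcal S(\varphi)R_0^{-\kappa_0}
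\end{equation}
for all $\varphi\in C_c^\infty(X)$, or $\Lambda$ is within $R_0^{A_0}(\log N)^{A_0}/N$ of a periodic $H$-orbit of volume at most $R_0$.
\end{thm}

If $Hg'\Z^3$ is periodic of volume at most $R_0$, then $Q_0\circ g'$ is a multiple of an integral form whose determinant is $\ll R_0^{O(1)}$ in absolute value. This is the comparison between volume and discriminant, see~\cite[\S17.3]{EMV}.

\begin{thm}[Bourgain and Demeter]\label{thm:BD}
Let $1\leq Z\leq L$ and $\Lambda\in X$. Let $(c_x)$ be complex numbers indexed by the $x\in\Lambda$ with $L\leq h\leq2L$, $0\leq\theta\leq1$ and $|s|\leq Z$. Then for every $\varepsilon>0$,
\[
\int_{\R^3/\Lambda^*}\Bigl|\sum_xc_xe(\xi\cdot x)\Bigr|^6\dd\xi
\ll_\varepsilon L^\varepsilon\biggl(\sum_\tau\Bigl(\sum_{\theta(x)\in\tau}|c_x|\Bigr)^2\biggr)^3,
\]
where $\tau$ runs over the intervals $[jZ/L,(j+1)Z/L)$, $j\in\Z$.
\end{thm}

Indeed, the points $x/L$ lie within $O((Z/L)^2)$ of the cone $Q_0=0$. One applies $\ell^2$ decoupling~\cite[Thm.~1.2]{BD} in $L^6$, with sectors of aperture $Z/L$, on balls whose radii tend to infinity, and bounds the sum over each sector trivially. The constant does not depend on $\Lambda$.

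We also use the formulas of Siegel~\cite{Sie} and Rogers~\cite{Rog}. For a bounded, compactly supported, measurable $F\geq0$, the sum $\sum_{x\in\Lambda\setminus0}F(x)$ has mean $\int F$ over $X$, and mean square $\ll(\int F)^2+\int F^2$. Lastly, a polynomial $P\neq0$ of degree at most $2$ satisfies, on any interval $J$,
\begin{equation}\label{eq:remez}
\bigl|\{r\in J:|P(r)|\leq\varepsilon\sup\nolimits_J|P|\}\bigr|\ll\varepsilon^{1/2}|J|.
\end{equation}

\subsection*{A random lattice}
Given a large number $L$ and functions $w,\psi$ on $\R$, put
\[
E(\Lambda,\chi;w,\psi)=\frac2L\sum_{x\in\Lambda}\chi(x)f(h/L)\,w(\theta)\,\psi(s).
\]

\begin{prop}\label{prop:random}
Let $Z\geq2$ and $L\geq Z^{A_2}$, where $A_2=10^6$. Let $w\geq0$ be supported in $[0,1]$, with $|w|,|w'|\ll1$. Let $\psi$ be a real $C^1$ function supported in $[-Z,Z]$, with $|\psi|,|\psi'|\leq Z$ and $\int\psi=0$. Then
\[
m_X\Bigl\{\Lambda:\ \max_\chi|E(\Lambda,\chi;w,\psi)|\geq1/Z\Bigr\}\ll1/Z.
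\]
\end{prop}

There are about $L^3$ essentially different characters, and the second moment saves only a factor $L$ for each, so a union bound is of no use. We shall show instead that three short arcs of the cone already confine an offending character to a short list. (The principle that a large Fourier coefficient confines a point of a torus to a few small balls is familiar from~\cite{BFLM}.) We then deform the lattice so that the list is preserved while the points over the other arcs are reshuffled.

The proof occupies this subsection and the next three, in which we drop $\psi$ from the notation. We may assume that $Z$ is large. Put
\[
Y=Z^{22},\qquad \delta=L^{-1/150},\qquad\rho=\delta^{15}=L^{-1/10},\qquad K=\rho^{-1}Y^{-2}.
\]
Let $\cN(\Lambda;I,t)$ be the number of $x\in\Lambda$ with $L/2\leq h\leq3L$, $\theta\in I$ and $|s|\leq t$. When $L|I|t\geq1$, its mean square over $X$ is $\ll(L|I|t)^2$.

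Write $w=\sum_jw_j$, where $w_j(\theta)=w(\theta)\max(0,1-|\theta/\rho-j|)$. We keep only the indices with $0\leq j\rho\leq2$, of which there are at most $3/\rho$, and we put $I_j=[(j-2)\rho,(j+2)\rho]$. Let $\cB_0$ be the part of the set in the proposition on which
\begin{equation}\label{eq:B0}
\sum_j\cN(\Lambda;I_j,Z)^2\leq Z^3\rho L^2.
\end{equation}
By Markov's inequality, the remaining part has measure $\ll1/Z$.

Let $\Lambda\in\cB_0$, and choose $\chi$ with $|E(\Lambda,\chi;w)|\geq1/Z$. Call $j$ \emph{large} if
\begin{equation}\label{eq:large}
|E(\Lambda,\chi;w_j)|\geq\rho/(6Z).
\end{equation}
The other indices contribute at most $1/(2Z)$ in total, and~\eqref{eq:B0} gives $\sum_j|E(\Lambda,\chi;w_j)|^2\ll Z^5\rho$. By the Cauchy--Schwarz inequality there are $\gg Z^{-7}/\rho$ large indices. Hence there are $\gg Z^{-21}\rho^{-3}$ triples $(j_1,j_2,j_3)$ of large indices for which the points $\theta_i=j_i\rho$ are $Z^{-8}$-separated.

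Fix any triple with this separation. Let $\cB_1$ be the set of $\Lambda\in\cB_0$ having a character which satisfies $|E(\Lambda,\chi;w)|\geq1/Z$ and satisfies~\eqref{eq:large} for $j=j_1,j_2,j_3$. As there are $\ll\rho^{-3}$ triples, the proposition will follow from
\begin{equation}\label{eq:goal}
m_X(\cB_1)\ll1/Y.
\end{equation}

\subsection*{Moving the lattice}
For $z=(z_0,z_1)\in[-K,K]^2$, put
\[
W_z(\theta)=(z_0+z_1\theta)\,\Pi(\theta),\qquad\Pi(\theta)=(\theta-\theta_1)(\theta-\theta_2)(\theta-\theta_3).
\]
Every polynomial of degree at most $4$ is of the form $q(p(\theta))$ for a quadratic form $q$, which is unique modulo $Q_0$. Let $B$ be the symmetric bilinear form with $B(x,x)=Q_0(x)$. We can thus find a traceless matrix $\mathsf X_z$, linear in $z$, with
\[
2B(p(\theta),\mathsf X_zp(\theta))=W_z(\theta).
\]
Put $g_z=\exp(L^{-2}\mathsf X_z)\in\SL_3(\R)$. Suppose that $L/2\leq h\leq3L$, $-1\leq\theta\leq2$ and $|s|\leq100K$. By~\eqref{eq:coord}, $g_z$ changes $h/L$ and $\theta$ by $O(K/L^2)$, and
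\begin{equation}\label{eq:shear}
s(g_zx)=s+(h/L)^2\,W_z(\theta)+O(K/L).
\end{equation}
Note that $|W_z|\ll K\rho=Y^{-2}$ on the three intervals $I_{j_i}$.

Let $\Omega$ be the set of $x\in\Lambda$ in the range just described. Since $g_z^{-1}=g_{-z}$, every point of $g_z\Lambda$ which contributes to one of our sums lies in $g_z\Omega$. Define the model sum
\[
E_z(\chi)=\frac2L\sum_{x\in\Lambda}\chi(x)f(h/L)\,w(\theta)\,\psi\bigl(s+(h/L)^2W_z(\theta)\bigr),
\]
whose nonzero terms also come from $\Omega$. Partition $[0,1]$ into intervals $I$ with lengths between $\delta$ and $2\delta$, and let $n_I(z)$ be the sum of the absolute values of the terms of $E_z(\chi)$ with $\theta\in I$, the factor $2/L$ included. Let $\pi$ be the probability measure $K^{-2}\phi(z_0/K)\phi(z_1/K)\dd z$.

Call $\Lambda$ \emph{regular} if the following hold for $i=1,2,3$.
\begin{enumerate}[label=(\alph*)]
\item $\Lambda^*$ has no nonzero vector of norm less than $1/Y$.
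\item $\#\Omega\leq YLK$ and $\cN(\Lambda;I_{j_i},2Z)\leq YZ\rho L$.
\item $\sum_\tau\cN(\Lambda;\tau,Z)^2\leq YZ^3\rho L$, where $\tau$ runs over the intervals of Theorem~\ref{thm:BD} that meet $I_{j_i}$.
\item $\int\sum_In_I(z)^2\dd\pi(z)\leq YZ^4\delta$.
\end{enumerate}
By the formulas of Siegel and Rogers and Markov's inequality, each condition fails on a set of measure $\ll1/Y$. Since $m_X$ is invariant,
\[
m_X(\cB_1)=\int_X\pi\{z:g_z\Lambda\in\cB_1\}\dd m_X(\Lambda).
\]
To prove~\eqref{eq:goal}, it is therefore enough to fix a regular $\Lambda$ and show that
\begin{equation}\label{eq:goal2}
\pi\{z:g_z\Lambda\in\cB_1\}\ll1/Y.
\end{equation}

\subsection*{A short list of characters}
Let $\cL$ be the set of characters $\chi$ of $\Lambda$ with $|E(\Lambda,\chi;w_{j_i})|\geq\rho/(12Z)$ for $i=1,2,3$.

\begin{lem}\label{lem:list}
There is a set $\cL'$ of $\ll Y^{33}L^{1/300}$ characters such that every $\chi\in\cL$ satisfies $\max_\Omega|\chi-\chi'|\leq1/Y$ for some $\chi'\in\cL'$.
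\end{lem}

\begin{proof}
Write $\frac L2E(\Lambda,\chi;w_{j_i})=S_i(\xi)=\sum_xc_xe(\xi\cdot x)$, where $\chi=e(\xi\cdot{})$ and $|c_x|\ll Z$. Theorem~\ref{thm:BD} with $\varepsilon=1/900$, together with~(c), gives
\begin{equation}\label{eq:L6}
\int_{\R^3/\Lambda^*}|S_i|^6\ll L^\varepsilon(YZ^5\rho L)^3\leq L^\varepsilon Y^4(\rho L)^3.
\end{equation}
Consider the parallelepiped
\[
\mathsf P_i=\bigl\{\zeta\in\R^3:\ |\zeta\cdot p^{(l)}(\theta_i)|\leq Y^{-2}\rho^{-l}L^{-1}\ \text{ for }l=0,1,2\bigr\}.
\]
Its volume is $8Y^{-6}(\rho L)^{-3}$. Its diameter is $\ll L^{-4/5}$, so it injects into $\R^3/\Lambda^*$ by~(a). If $c_x\neq0$ and $\zeta\in\mathsf P_i$, then expanding~\eqref{eq:coord} about $\theta_i$ shows that $|\zeta\cdot x|\ll Y^{-2}$. By~(b),
\[
|S_i(\xi+\zeta)-S_i(\xi)|\ll Z^2\rho L/Y.
\]
Thus, if $|S_i(\xi)|\geq\rho L/(24Z)$, then $|S_i|\geq\rho L/(48Z)$ throughout $\xi+\mathsf P_i$. Choose a maximal family of such $\xi$ for which the sets $\xi+\mathsf P_i$ are disjoint in the torus. By~\eqref{eq:L6} it has $\ll L^\varepsilon Y^{11}$ members, and the sets $\xi+2\mathsf P_i$ cover $\cL$.

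Intersecting the three covers gives a cover of $\cL$ by $\ll L^{3\varepsilon}Y^{33}$ sets. Let $\xi,\xi'$ lie in one of them. Then $\xi-\xi'$ is congruent modulo $\Lambda^*$ to a vector $\zeta_i\in4\mathsf P_i$ for each $i$, and by~(a) the three vectors coincide. Call their common value $\zeta$. The quadratic polynomial $\zeta\cdot p(\theta)$ is $\ll Y^{-2}L^{-1}$ at three $Z^{-8}$-separated points. Hence $\norm\zeta\ll Z^{16}Y^{-2}L^{-1}$. Since $\norm x\ll L$ on $\Omega$, the two characters differ there by at most $1/Y$. We take one character from each nonempty set of the cover.
\end{proof}

\subsection*{Excluding the characters on the list}
Suppose that $g_z\Lambda\in\cB_1$, and let $\chi\circ g_z^{-1}$ be a character witnessing this. We claim that
\begin{equation}\label{eq:claim}
|E_z(\chi')|\geq1/(2Z)\qquad\text{for some }\chi'\in\cL'.
\end{equation}

First compare $E(g_z(\Lambda,\chi);w_{j_i})$ with $E(\Lambda,\chi;w_{j_i})$. By~\eqref{eq:shear} and the remark after it, only points counted by $\cN(\Lambda;I_{j_i},2Z)$ contribute, and the weight $f(h/L)w_{j_i}(\theta)\psi(s)$ of each changes by $\ll Z/Y^2$. By~(b), the two sums differ by $\ll Z^2\rho/Y$. Hence $\chi\in\cL$, and Lemma~\ref{lem:list} provides $\chi'\in\cL'$.

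Next, \eqref{eq:B0} gives $\cN(g_z\Lambda;[0,1],Z)\ll Z^2L$. Replacing $\chi$ by $\chi'$ therefore changes $E(g_z(\Lambda,\chi);w)$ by $\ll Z^3/Y$. Finally, by~\eqref{eq:shear} and~(b),
\[
E(g_z(\Lambda,\chi');w)=E_z(\chi')+O(YZK^2/L).
\]
This proves~\eqref{eq:claim}.

\begin{lem}\label{lem:variance}
Every character $\chi$ of $\Lambda$ satisfies $\int|E_z(\chi)|^2\dd\pi(z)\ll Y^5\delta$.
\end{lem}

\begin{proof}
Split $E_z(\chi)$ according to the intervals $I$. The $O(1)$ intervals within $\delta$ of some $\theta_i$ give a sum whose square is $\ll\sum_In_I(z)^2$ in absolute value. Expand the square of the absolute value of the remaining sum. Pairs of equal or adjacent intervals again contribute $\ll\sum_In_I(z)^2$. By~(d), the integral of these contributions is $\ll YZ^4\delta$.

What is left is a sum over pairs $x,x'\in\Omega$ with
\[
|\theta-\theta'|\geq\delta,\qquad|\Pi(\theta)|\geq\delta^3,\qquad|\Pi(\theta')|\geq\delta^3,
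\]
and $L\leq h,h'\leq2L$. For such a pair, the linear map
\[
z\longmapsto\bigl((h/L)^2W_z(\theta),\ (h'/L)^2W_z(\theta')\bigr)
\]
has bounded norm and determinant at least $\delta^7$ in absolute value. It carries $\pi$ to a smooth density $\varrho$ with $\norm{\nabla\varrho}\ll K^{-3}\delta^{-14}$. As $\int\psi=0$, we may subtract $\varrho(-s,t')$ from $\varrho(t,t')$ in the integral below, and we obtain
\[
\biggl|\iint\psi(s+t)\psi(s'+t')\varrho(t,t')\dd t\dd t'\biggr|\ll Z^5K^{-3}\delta^{-14}.
\]
By~(b) there are at most $(YLK)^2$ pairs, and each has a coefficient $\ll L^{-2}$. Their total is $\ll Y^2Z^5\delta^{-14}/K\leq Y^5\delta$.
\end{proof}

By~\eqref{eq:claim}, the two lemmas and Chebyshev's inequality,
\[
\pi\{z:g_z\Lambda\in\cB_1\}\ll Y^{33}L^{1/300}\cdot Z^2Y^5\delta\leq Y^{39}L^{-1/300}\leq1/Y.
\]
This is~\eqref{eq:goal2}, and Proposition~\ref{prop:random} is proved.\qed

\subsection*{From a random lattice to a fixed form}
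We now prove Theorem~\ref{thm:fourier}. Proposition~\ref{prop:random} allows us to replace the thin shell around the cone by a thicker one, to which Poisson summation applies. From here on, implied constants may depend on $Q$.

Let $R_0$ be a small absolute power of $R$, and let $V$ be a small absolute power of $R_0$. Put
\[
M=V^4,\qquad Z=V^9,\qquad L=Z^{A_2},\qquad N=T/L,\qquad\Lambda_Q=g\Z^3.
\]
Apply Theorem~\ref{thm:LMWY} to $\Lambda_Q$. In its second case there is a periodic orbit $Hg'\Z^3$ of volume at most $R_0$ with $\norm{g'-g}\ll T^{-2/3}$, provided $A_1$ is large. The corresponding integral form $Q'$ has $\norm{Q'}\ll|\det Q'|^{1/3}\ll R_0^{O(1)}$, because $g'$ is bounded. This gives part~(2). We may therefore assume~\eqref{eq:equi}.

Let $s_0$ be the target divided by $c$. We shall choose $\kappa_2$ so that $R^{\kappa_2}\leq V^{1/3}$; thus $|s_0|\leq V$. Put $L'=L/M$ and
\begin{gather*}
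\psi_0(s)=V\phi(V(s-s_0)),\qquad\psi_1(s)=M^{-2}\phi(s/M^2),\\
w(\theta)=\int\phi(r)\,L'\phi(L'(\theta-r))\dd r.
\end{gather*}
Proposition~\ref{prop:random} applies to $w$ and $\psi=\psi_0-\psi_1$.

\emph{The thick shell.} Let $F(x)=2f(h)\phi(\theta)\phi(s)$, a smooth compactly supported function on $\R^3$, and put
\[
\Theta(\Lambda,\chi)=M^{-3}\sum_{x\in\Lambda}\chi(x)F(x/M),\qquad
\Xi(\Lambda)=\sum_{m\in\Lambda^*\setminus0}(1+V\norm m)^{-4}.
\]
The formula for the action of $a(L')u_r$ gives
\begin{equation}\label{eq:thick}
E(\Lambda,\chi;w,\psi_1)=\int\phi(r)\,\Theta\bigl(a(L')u_r(\Lambda,\chi)\bigr)\dd r.
\end{equation}
Let $y_0$ be a shortest vector representing $\chi$. Any other representative $y$ satisfies $\norm y\geq\norm{y-y_0}/2$, so Poisson summation gives
\begin{equation}\label{eq:poisson}
\Theta(\Lambda,\chi)=\sum_{y\in y_0+\Lambda^*}\widehat F(My)=\widehat F(My_0)+O(\Xi(\Lambda)).
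\end{equation}

\emph{Good directions.} Define
\[
\Delta(\Lambda)=\max_\chi|E(\Lambda,\chi;w,\psi_0-\psi_1)|+\int\phi(r)\,\Xi(a(L')u_r\Lambda)\dd r.
\]
Let $X_0$ be the set of lattices with $\Delta\leq2/V$ that have no nonzero vector of norm less than $1/V$. Since $\int\Xi\dd m_X\ll V^{-3}$, Proposition~\ref{prop:random} shows that $m_X(X\setminus X_0)\ll1/V$.

If $\Lambda\in X_0$ and $\norm{g_1-1}\leq L^{-10}$, then $\Delta(g_1\Lambda)\leq3/V$. Indeed, the sum $E$ has $\ll(VL)^3$ terms, each of which changes by $\ll ZL^{-9}$, and the second term of $\Delta$ changes by a factor $1+O(L^{-8})$. Convolve the indicator of $X_0$ with a bump function at scale $L^{-10}$. The result is a function $\varphi\in C_c^\infty(X)$ with values in $[0,1]$, with $\int\varphi\dd m_X=m_X(X_0)$ and $\mathcal S(\varphi)\ll L^{O(1)}$, which vanishes where $\Delta>3/V$. We fix the exponent defining $V$ so that $\mathcal S(\varphi)R_0^{-\kappa_0}\ll1/V$. Then~\eqref{eq:equi} shows that
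\[
\cG=\bigl\{r\in[0,1-1/N]:\ \Delta(a(N)u_r\Lambda_Q)\leq3/V\bigr\}
\]
has measure $1-O(1/V)$.

For $v\in\Z^3$, let $(h,\theta,s)$ be the coordinates of $gv$, and set
\[
\nu(v)=\frac2T\,f(h/T)\,\psi_0(s)\int_{\cG}Nw(N(\theta-r))\dd r,
\]
with $\nu(v)=0$ if $h\leq0$. The integral is at most $1$, and vanishes unless $0\leq\theta\leq1$. So $\nu$ has the size and support required in part~(1).

Fix $\xi\in[-\frac12,\frac12]^3$, put $\eta=(g^{\mathsf T})^{-1}\xi$, and let $\chi=e(\eta\cdot{})$ on $\Lambda_Q$. Write
\[
(\Lambda_r,\chi_r)=a(T/M)u_r(\Lambda_Q,\chi),\qquad\omega(r)=\int_{\cG}N\phi(N(r-r'))\dd r'.
\]
Then $0\leq\omega\leq1_{[0,1]}$ and $\int\omega=1-O(1/V)$. We have $a(L')u_{r'}a(N)u_r=a(T/M)u_{r+r'/N}$. The definition of $\cG$ and~\eqref{eq:thick} therefore give $\int\omega(r)\Xi(\Lambda_r)\dd r\leq3/V$ and
\[
\widehat\nu(\xi)=\int_{\cG}E\bigl(a(N)u_r(\Lambda_Q,\chi);w,\psi_0\bigr)\dd r
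=\int\omega(r)\Theta(\Lambda_r,\chi_r)\dd r+O(1/V).
\]
Let $y_0(r)$ be a shortest representative of $\chi_r$. By~\eqref{eq:poisson},
\begin{equation}\label{eq:nuhat}
\widehat\nu(\xi)=\int_0^1\widehat F(My_0(r))\dd r+O(1/V).
\end{equation}

\emph{Only one representative matters.} The representatives of $\chi_r$ are the vectors
\[
y^{[r]}=\Bigl(\tfrac MTP_y''(r),\ -P_y'(r),\ \tfrac TMP_y(r)\Bigr),\qquad P_y(r)=y\cdot p(r),
\]
with $y\in\eta+\Lambda_Q^*$. We claim that
\begin{equation}\label{eq:others}
\bigl|\{r\in[0,1]:\ \norm{y^{[r]}}\leq V^{-2}\text{ for some }y\neq\eta\}\bigr|\ll V^{-1/2}.
\end{equation}
The argument is of the kind used in~\cite{BV}. Let $\mathcal K$ be the set of $r\in[0,1]$ for which $\Lambda_r^*$ has a nonzero vector of norm less than $2/V$. On $\mathcal K$ we have $\Xi(\Lambda_r)\gg1$, and so
\[
|\mathcal K|\leq\int_{\mathcal K}\omega+\int_0^1(1-\omega)\ll1/V.
\]
Consider the components $J$ of the sets $\{r\in[0,1]:\norm{y^{[r]}}<1/V\}$, for all $y\neq\eta$. There are finitely many. Since $\norm y\gg1$, none is all of $[0,1]$, and hence $\norm{y^{[r]}}=1/V$ at an endpoint of $J$. By~\eqref{eq:remez}, the part of $J$ where $\norm{y^{[r]}}\leq V^{-2}$ has measure $\ll V^{-1/2}|J|$.

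A point outside $\mathcal K$ lies in at most one $J$. Thus the components with $|J\cap\mathcal K|\leq|J|/2$ have total length at most $2$. The union of the other components has measure at most $4|\mathcal K|$, as one sees by passing to a subcover of multiplicity two. This proves~\eqref{eq:others}.

For $r$ outside the set in~\eqref{eq:others}, either $y_0(r)=\eta^{[r]}$, or both vectors have norm greater than $V^{-2}$. In the second case $\widehat F(My_0(r))$ and $\widehat F(M\eta^{[r]})$ are both $\ll V^{-2}$. So we may replace $y_0(r)$ by $\eta^{[r]}$ in~\eqref{eq:nuhat}, at a cost of $O(V^{-1/2})$.

It remains to compare
\[
\int_0^1\widehat F(M\eta^{[r]})\dd r\qquad\text{with}\qquad\widehat\sigma(T\xi)=\int_0^1\widehat F\bigl(0,0,TP_\eta(r)\bigr)\dd r.
\]
They differ by $\ll M\norm\xi$, since $\widehat F$ is Lipschitz. Also, both integrands are $\ll(1+T|P_\eta(r)|)^{-1}$, so by~\eqref{eq:remez} both integrals are $\ll(T\norm\xi)^{-1/2}$. The difference is thus $\ll MT^{-1/3}$ for every $\xi$. Altogether
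\[
\widehat\nu(\xi)=\widehat\sigma(T\xi)+O(V^{-1/2}),
\]
which proves Theorem~\ref{thm:fourier}.\qed

\subsection*{From the Fourier estimate to dense sets}
Put $\kappa_1=\kappa_2/(12A_1)$. Fix an everywhere positive Schwartz function $\mathsf k$ on $\R^3$, with integral $1$ and with $\widehat{\mathsf k}$ supported in $[-\frac14,\frac14]^3$. By Poisson summation, the function $v\mapsto\int\mathsf k(v-T_1x)\dd\sigma(x)$ on $\Z^3$ has Fourier transform
\[
\widehat{\mathsf k}(\xi)\,\widehat\sigma(T_1\xi)=\widehat\sigma(T_1\xi)+O(T_1^{-1/2})
\]
on $[-\frac12,\frac12]^3$. Suppose that part~(1) of Theorem~\ref{thm:fourier} holds at the scale $T_1$, with $R=T_1^{1/A_1}$. Parseval's identity then gives, for every finitely supported $\Phi:\Z^3\to[0,\infty)$,
\begin{equation}\label{eq:transfer}
\sum_v\nu(v)\Phi(v)=\int\sum_v\mathsf k(v-T_1x)\Phi(v)\dd\sigma(x)+O\bigl(T_1^{-12\kappa_1}\norm{\widehat\Phi}_1\bigr).
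\end{equation}
We shall use scales with $T^{1-\kappa_1}\ll T_1\ll T$. At such a scale, part~(2) of Theorem~\ref{thm:fourier} implies part~(2) of Theorem~\ref{thm:digits}, and $R^{\kappa_2}\geq T^{\kappa_1}$. We may therefore assume from now on that~\eqref{eq:transfer} is available for every target $|s|\leq T^{\kappa_1}$.

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Let $\Phi(v)=\#(S\cap(S+v))$, so that $\norm{\widehat\Phi}_1=\#S$. Put $\alpha=\#S/T^3$, $\widetilde S=S+[0,1)^3$ and $\Psi(x)=\vol(\widetilde S\cap(\widetilde S+x))$. Then
\[
\Psi(x)\ll\sum_v\mathsf k(v-x)\Phi(v).
\]
Fix $r\in[0,1]$. The Cauchy--Schwarz inequality over the lines parallel to $g^{-1}p(r)$ gives
\[
\int_0^\infty\Psi(t\,g^{-1}p(r))\dd t\gg\alpha^2T^4.
\]
Since $\Psi\leq\alpha T^3$, the same bound holds for the integral over a range $\alpha T\ll t\ll T$. Substitute $t=T_1h$ and integrate against $f(h)\dd h\dd r$. We find a scale $\alpha T\ll T_1\ll T$ with
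\[
\int\Psi(T_1x)\dd\sigma(x)\gg\alpha\cdot\#S.
\]
As $\alpha\geq T^{-\kappa_1}$, the right side of~\eqref{eq:transfer} is positive.
\end{proof}

\subsection*{From the Fourier estimate to missing digits}
We prove a slightly more general statement, which is needed for Corollary~\ref{cor:digits}. Theorem~\ref{thm:digits} is the case $n=3$, $\iota=\mathrm{id}$.

\begin{prop}\label{prop:digits}
Let $n\geq3$ and $\gamma=3\kappa_1/n$. Suppose that $b$ is sufficiently large in terms of $n$, and that $\#\cD\leq b^\gamma$. Let $\iota:\Z^3\to\Z^n$ be an injective homomorphism whose image contains $(1,\dots,1)$. Then the conclusion of Theorem~\ref{thm:digits} holds, for $T$ large in terms of $Q$, $b$ and $\iota$, with the conditions on $v$ replaced by $\iota(v)\in\cC^n$ and $\norm{\iota(v)}\leq T$.
\end{prop}

\begin{proof}
In estimates involving $T$, the implied constants may depend on $Q$, $b$ and $\iota$. Let $k$ be the least integer with $b^k>T$, and let $\Phi(v)$ be the indicator of the event that all coordinates of $\iota(v)$ lie in $\cC\cap(-b^k,b^k)$.

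\emph{The $L^1$ norm.} This bound is standard, cf.~\cite{DM,May}. The exponential sum over the positive elements of $\cC$ with exactly $j$ digits is at most $\prod_{i<j}G(b^it)$ in absolute value, where
\[
G(t)=\min\bigl(b,\ \operatorname{dist}(t,\Z)^{-1}\bigr)+\#\cD+1.
\]
For every $t$,
\[
\frac1b\sum_{a=0}^{b-1}G\Bigl(\frac{t+a}b\Bigr)\leq\#\cD+O(\log b)\leq b^{2\gamma}.
\]
By induction on $j$, the product has integral at most $b^{2\gamma j}$ over $[0,1]$. Hence the indicator of $\cC\cap(-b^k,b^k)$ is the Fourier transform of a measure of total variation at most $2kb^{2\gamma k}$. Such a bound is preserved by composition with a homomorphism, and is submultiplicative. Therefore
\begin{equation}\label{eq:L1}
\norm{\widehat\Phi}_1\ll(\log T)^n\,T^{6\kappa_1}.
\end{equation}

\emph{Digits along a ray.} Extend $\iota$ linearly to $\R^3$, and let $\alpha_i(r)$ be the $i$-th coordinate of $\iota(g^{-1}p(r))$. No coordinate of $\iota$ is identically zero, so no $\alpha_i$ is the zero polynomial. Choose an interval $J\subset[0,1]$ on which all $|\alpha_i|\gg1$. Let $\cD'$ be the set of digits within distance $2$ of $\cD\cup\{0\}$ modulo $b$; then $\#\cD'\leq10b^\gamma$. Let $T_*$ be a small constant multiple of $T$. We claim that for each $r\in J$ there is a set
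\begin{equation}\label{eq:ray}
\cT_r\subset[T_*/b^2,\,T_*]\qquad\text{with}\qquad|\cT_r|\gg2^{-k}T,
\end{equation}
such that for $t\in\cT_r$ none of the integers $\lfloor t|\alpha_i(r)|\rfloor$ has a digit in $\cD'$.

We use nested intervals. Put $\beta=1/(n+1)$. Choose $T_0\in[T_*/b,T_*]$ so that each of the $n$ numbers $\log_b(T_0|\alpha_i|)$ has fractional part at least $\beta$; this is possible since $n\beta<1$. The $t$ for which the digit of $\lfloor t|\alpha_i|\rfloor$ in position $j$ lies in $\cD'$ are contained in a periodic union of intervals of length $\ell_{ij}=b^j/|\alpha_i|$, with $\#\cD'$ intervals in each period $b\ell_{ij}$. By the choice of $T_0$,
\[
T_0b^{-m-1}<\ell_{ij}\leq T_0b^{-m-\beta}
\]
for an integer $m=m(i,j)\leq k$. For fixed $i$, different $j$ give different $m$. If $m<0$ and $t\leq T_0$, then position $j$ lies beyond the leading digit, and there is no condition.

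Start with $[0,T_0]$. At stage $m=0,1,\dots,k$, divide each surviving interval into $b$ equal parts, and discard the parts that meet a forbidden interval with $m(i,j)=m$. At stage $0$, discard the leftmost part as well. The interval being divided is shorter than each of the relevant periods. So the number of its parts that are discarded is at most
\[
2n\cdot\#\cD'\cdot(b^{1-\beta}+2)+1\leq b/2,
\]
because $\gamma\leq\beta/2$ and $b$ is large. The surviving set satisfies~\eqref{eq:ray}.

\emph{Passing to a lattice point.} Let $r\in J$ and $t\in\cT_r$, and let $v_0\in\Z^3$ be nearest to $t\,g^{-1}p(r)$. There is $j_1$, depending only on $\iota$, such that $|\iota(v_0)_i|$ and $\lfloor t|\alpha_i|\rfloor$ differ by at most $b^{j_1}$. Choose an integer $0\leq d<b^{j_1}$ so that the last $j_1$ digits of every $|\iota(v_0)_i+d|$ avoid $\cD$. This can be done by choosing the digits of $d$ from the lowest upward, since at each step at most $n\cdot\#\cD<b$ choices are excluded.

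Let $\iota(v^*)=(1,\dots,1)$, and put $v=v_0+dv^*$. Then $|\iota(v)_i|$ and $\lfloor t|\alpha_i|\rfloor$ differ by less than $2b^{j_1}$. By the definition of $\cD'$, their digits above position $j_1$ agree, and the digit of $|\iota(v)_i|$ in position $j_1$ is not in $\cD$. Thus $\Phi(v)=1$, and $v$ is at a bounded distance from $t\,g^{-1}p(r)$. Consequently
\[
\sum_v\mathsf k\bigl(v-t\,g^{-1}p(r)\bigr)\Phi(v)\gg1\qquad(r\in J,\ t\in\cT_r).
\]

\emph{Conclusion.} By~\eqref{eq:ray},
\[
\int_0^\infty\!\!\int_J\int f(h)\,1_{\cT_r}(T_1h)\dd h\dd r\dd T_1\gg2^{-k}T.
\]
Hence, for some $T_1\in[T_*/(2b^2),T_*]$, the main term in~\eqref{eq:transfer} is $\gg2^{-k}$. This is $\gg T^{-\kappa_1}$ once $b\geq2^{1/\kappa_1}$. By~\eqref{eq:L1}, the error term is $\ll T^{-5\kappa_1}$. So $\sum\nu\Phi\gg T^{-\kappa_1}$. Since $\nu\ll T^{1/A_1-1}$ and $A_1\geq1000$, at least $T^{0.99}$ vectors in the support of $\nu$ have $\Phi(v)=1$. They satisfy $\norm{\iota(v)}\leq T$ if $T_*/T$ was chosen small enough.
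\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:digits}]
The vector $\mathbf 1=(1,\dots,1)$ lies in a real plane on which $Q$ has signature $(1,1)$. Hence the pairs $(x,x')$ for which $\mathbf 1,x,x'$ span a three dimensional space on which $Q$ is nondegenerate and indefinite form a nonempty open set. Choose a product $U\times U'$ of nonempty open sets inside it, and a rational $x'\in U'$ with $Q(x')\neq0$. If $Q(x)/Q(x')$ were rational for every rational $x\in U$, then $Q$ would not be irrational. So there is $\iota$ as in Proposition~\ref{prop:digits} for which the ternary form $Q_1=Q\circ\iota$ is nondegenerate, indefinite and irrational.

Suppose that $Q_1$ satisfied part~(2) of Theorem~\ref{thm:digits} for all large $T=2^j$. Two nonproportional integral forms of norm at most $(2T)^{1/10}$ make an angle $\gg T^{-1/5}$. But the approximants at $T$ and $2T$ both make an angle $\ll T^{-1/3}$ with the line through $Q_1$. The approximants would therefore eventually all be proportional, and $Q_1$ would be a multiple of them, a contradiction.

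Thus part~(1) holds for arbitrarily large $T$. Applied to the target $s+2T^{-\kappa_1}$, it gives at least $T^{0.99}$ vectors $v\in\cC^n$ with $\norm v\leq T$ and
\[
0<Q(v)-s\leq3T^{-\kappa_1}<\norm v^{-\kappa_1/2}.\qedhere
\]
\end{proof}

\end{document}
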